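\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\Dav}{\mathrm{Dav}}
\newcommand{\Sal}{\mathrm{Sal}}

\title{Schwarz Genus and Cohomology of Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

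\begin{abstract}
For an arbitrary Artin group, we find the highest degree in which a twisted cohomology class of the Coxeter group has non-zero pullback. We deduce the Schwarz genus of the associated covering, exactly outside one borderline family and up to $1$ inside it. In particular, the Smale--Vassiliev genus of the general equation of degree $n$ is $n+1-\min_\ell\alpha_\ell(n)$ for every $n$, where $\alpha_\ell(n)$ is the digit sum of $n$ in the prime base $\ell$. The proof combines (A) quotients of the Salvetti complex adapted to Sylow subgroups with (B) the transfer in stable cohomotopy.
\end{abstract}

\maketitle

\section{Introduction}
A Coxeter graph $\G$ determines a Coxeter group $W(\G)$, an Artin group $A(\G)$ and a projection $p:A(\G)\to W(\G)$. The projection is the monodromy of a regular covering
\begin{equation}\label{cover}
M(\G)\longrightarrow N(\G)=M(\G)/W(\G),
\end{equation}
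in which $M(\G)$ is the complement of the complexified reflection arrangement. For the graph of type $A_{n-1}$, the two groups are the symmetric group $\Sym_n$ and the braid group. Up to homotopy, $N(\G)$ is then the space of monic complex polynomials of degree $n$ with simple roots, and a point of the covering is an ordering of the roots.

The {\it Schwarz genus} $g(\G)$ is the least number of open sets needed to cover $N(\G)$ so that (\ref{cover}) has a section over each of them. Smale \cite{Smale} showed that an algorithm which approximates the roots of polynomials of degree $n$ closely enough must branch at least $g(A_{n-1})-1$ times. Vassiliev \cite{Vassiliev} then proved
\[
n+1-\alpha(n)\leq g(A_{n-1})\leq n,\qquad \alpha(n):=\min_{\ell\text{ prime}}\alpha_\ell(n),
\]
where $\alpha_\ell(n)$ is the sum of the digits of $n$ in base $\ell$. The two bounds agree only for prime powers. De Concini, Procesi and Salvetti \cite{DPS} found that the genus is $5$ for $n=6$, and Arone \cite{Arone} showed that it is less than $n$ when $n$ is neither a prime power nor twice a prime power. To our knowledge, the remaining values have been open. Results for other graphs are listed in Subsection \ref{genus}.

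Lower bounds for the genus come from cohomology classes of $W(\G)$ that survive in $A(\G)$. The one result of this kind for {\it all} Coxeter graphs that we start from is due to Akita and Liu \cite{AL}: the map $p_*:H_2(A(\G);\Z)\to H_2(W(\G);\Z)$ is onto, and it becomes an isomorphism modulo $2$. The recent proof of the $K(\pi,1)$ conjecture \cite{OpenAI} identifies the cohomology of $A(\G)$ with that of $N(\G)$ in all degrees, but it does not say which classes come from $W(\G)$. We determine the highest degree in which such classes exist, and we show that this degree governs the genus.

Put
\begin{equation}\label{k}
k(\G):=\max_{\ell,\,Q}\ \bigl(\rk Q+\vcd_\ell C_W(Q)\bigr).
\end{equation}
Here $\ell$ runs over the primes and $Q$ over the finite $\ell$-subgroups of $W=W(\G)$, including the trivial one. The number $\rk Q$ is the codimension of the fixed space of $Q$, and $\vcd_\ell C_W(Q)$ is the virtual cohomological dimension at $\ell$ of its centralizer (Definition \ref{vcd}). Let $d(\G)$ be the largest rank of a finite parabolic subgroup. One always has $k(\G)\leq d(\G)\leq 2k(\G)$.

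\begin{thm}
Let $\G$ be any Coxeter graph.
\begin{enumerate}
\item The largest $j$ such that $H^j(W;V)\to H^j(N(\G);V)$ is non-zero for some $W$-module $V$ is $k(\G)$.
\item If $d(\G)<2k(\G)$, then
\[
g(\G)=k(\G)+1.
\]
If $d(\G)=2k(\G)$, then $g(\G)$ is $k(\G)+1$ or $k(\G)+2$.
\end{enumerate}
\end{thm}

The case $d(\G)=2k(\G)$ is very restricted. It requires every finite parabolic subgroup of largest rank to be a product of at least two odd dihedral groups, and it never occurs for crystallographic graphs (Proposition \ref{range}). We do not decide between the two values in that case. For braid groups the theorem says that Vassiliev's lower bound is always attained:
\[
g(A_{n-1})=n+1-\alpha(n)\qquad\text{for all }n\geq2.
\]
The same method gives the genus of the configuration spaces of $\R^r$ for all $r\geq 2$.

The idea is easiest to see for $\Sym_n$. A Sylow $\ell$-subgroup lies in a Young subgroup with $\alpha_\ell(n)$ blocks. If roots in different blocks are allowed to collide, the Young subgroup still acts freely, and the homotopy dimension drops to $n-\alpha_\ell(n)$. So all obstructions in higher degrees vanish on a covering of degree prime to $\ell$. Killing a primary obstruction on Sylow subgroups and transferring back is an idea of \"Ozaydin \cite{Ozaydin}. We apply it to a stable cohomotopy class, which carries the higher obstructions too. When $W$ is infinite, there is no single parabolic subgroup to pass to, and we decide separately over each cell of the Davis complex which hyperplanes to fill in.

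\section{Preliminaries}

This section fixes notation and states the known results that we use. General references are \cite{Davis} for Coxeter groups, \cite{Paris} for Artin groups and \cite{Brown} for group cohomology.

\subsection{Coxeter groups}\label{Coxeter}
Let $\G$ be a Coxeter graph with finite non-empty vertex set $S$ and labels $m(s,t)$, and let
\[
W=\langle S\mid (st)^{m(s,t)}=1 \text{ whenever } m(s,t)<\infty\rangle .
\]
We write $|w|$ for the length of $w\in W$ and put $\sgn(w)=(-1)^{|w|}$. A subset $T\subset S$ spans a full subgraph $\G_T$ and generates a subgroup $W_T$. It is {\it spherical} if $W_T$ is finite, so $d(\G)$ is the largest size of a spherical subset. Conjugates of the $W_T$ are called {\it parabolic subgroups}. The intersection of $W_T$ with any parabolic subgroup is conjugate in $W_T$ to some $W_I$ with $I\subset T$.

The group $W$ acts on $\R^S$ as a reflection group, with open fundamental chamber $c_0$ and Tits cone $U$. The fixed hyperplane of a reflection $r$ is its {\it wall}. It separates $c_0$ from $wc_0$ if and only if $|rw|<|w|$; for $w\in W_T$ this forces $r\in W_T$. Each finite subgroup $Q$ lies in a smallest parabolic subgroup $\overline Q$, which is finite and has the same fixed subspace as $Q$. The codimension of this subspace is denoted by $\rk Q$.

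The {\it Davis complex} $\Dav$ is a locally finite cell complex with one cell $\sigma$ for each coset $wW_T$ with $T$ spherical. Faces correspond to subcosets. The cell $\sigma$ is a convex polytope of dimension $\#T$, on which its stabilizer $W_\sigma=wW_Tw^{-1}$ acts as a reflection group. The action of $W$ on $\Dav$ is proper and cocompact, and every finite subgroup has a contractible fixed set. We orient all cells and write $[\sigma:\tau]$ for the incidence numbers.

If a group $G$ acts properly and cocompactly on a contractible complex $Y$, then $H^*(G;\Z G)\cong H^*_c(Y;\Z)$. In particular these groups do not change on passing to a subgroup of finite index. We need one consequence of Davis' computation for $G=W$.

\begin{thm}[{\cite[Section 8.5]{Davis}}]\label{Dav}
Each $H^j(W;\Z W)$ is a direct sum of finitely generated abelian groups.
\end{thm}

We say that $\ell$ is {\it invertible} on an abelian group if multiplication by $\ell$ is bijective.

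\begin{defn}\label{vcd}
Let $G$ be a virtually torsion-free group acting properly and cocompactly on a contractible complex. For a prime $\ell$, put
\[
\vcd_\ell G:=\max\{j\mid \ell\text{ is not invertible on }H^j(G;\Z G)\}.
\]
\end{defn}

For example, $\vcd_\ell G=0$ if $G$ is finite, and $\vcd_\ell G=n$ if $G$ is virtually $\Z^n$. If the groups $H^j(G;\Z G)$ are direct sums of finitely generated groups, then $\vcd_\ell G$ is the usual virtual cohomological dimension over the field $\F_\ell$.

\subsection{Artin groups}\label{Artin}
The Artin group $A(\G)$ has generators $a_s$ $(s\in S)$ and relations $a_sa_ta_s\cdots=a_ta_sa_t\cdots$, with $m(s,t)$ letters on each side, for $s\neq t$ and $m(s,t)<\infty$. The projection $p$ sends $a_s$ to $s$. Let $M(\G)$ be the complement of the complexified walls in $\mathrm{int}(U)+\sqrt{-1}\,\R^S$. The group $W$ acts freely and properly on it, and $N(\G)=M(\G)/W$ has fundamental group $A(\G)$ \cite{Lek}.

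For a finite parabolic subgroup $P$, let $\Ch(P)$ be the set of chambers into which the walls of the reflections of $P$ cut $\R^S$. The group $P$ acts simply transitively on $\Ch(P)$. If $c$ is a connected set missing these walls, we write $c|_P$ for the element of $\Ch(P)$ containing it.

\begin{defn}\label{Sal}
The {\it Salvetti complex} $\Sal$ has a cell $(\sigma,c)$ for each cell $\sigma$ of $\Dav$ and each $c\in\Ch(W_\sigma)$. This cell is a copy of the polytope $\sigma$, and its face corresponding to $\tau\subset\sigma$ is identified with $(\tau,c|_{W_\tau})$.
\end{defn}

The complex $\Sal$ has dimension $d(\G)$, and $W$ permutes its cells freely with finitely many orbits. The projection $\pi:\Sal\to\Dav$ is equivariant. It has a non-equivariant cellular section
\[
\theta:\Dav\to\Sal,\qquad \theta(\sigma)=(\sigma,c_0|_{W_\sigma}).
\]
For $I\subset T$ with $T$ spherical, let $W_T^I$ be the set of shortest representatives of the cosets in $W_T/W_I$, and put
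\[
\partial^T_I:=\sum_{u\in W_T^I}\sgn(u)\,u\in\Z W_T .
\]

\begin{thm}[\cite{Salvetti,CD}; see also \cite{Paris}]\label{Salvetti}
The spaces $\Sal$ and $M(\G)$ are $W$-equivariantly homotopy equivalent. The cells $e_T=\theta(W_T)$ form a $\Z W$-basis of the cellular chains of $\Sal$, and
\[
\partial e_T=\sum_{s\in T}\pm\,\partial^T_{T-\{s\}}\,e_{T-\{s\}}.
\]
\end{thm}

\begin{thm}[\cite{Brieskorn}]\label{Bri}
If $W$ is finite, then $H^*(M(\G);\Z)$ is free abelian.
\end{thm}

\subsection{$K(\pi,1)$ conjecture}\label{Kpi1}
The following statement was the $K(\pi,1)$ conjecture. Deligne \cite{Deligne} proved it for finite $W$, and the general case is in a recent preprint.

\begin{thm}[\cite{OpenAI}]\label{asph}
For every Coxeter graph $\G$, the space $N(\G)$ is aspherical.
\end{thm}

We use it only in Corollary \ref{group}, to pass from $N(\G)$ to $A(\G)$.

\subsection{Schwarz genus of $N(\G)$}\label{genus}
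For a discrete group $G$, let $E_mG$ be the join of $m+1$ copies of $G$. It is an $(m-1)$-connected free $G$-complex of dimension $m$, so it has the homotopy type of a wedge of $m$-spheres.

\begin{thm}[\cite{Schwarz}]\label{Sch}
A regular covering $X\to X/G$ with paracompact base has genus at most $m+1$ if and only if there is a $G$-map $X\to E_mG$.
\end{thm}

Such a $G$-map makes the classifying map $X/G\to BG$ factor through an $m$-dimensional complex. Hence
\begin{equation}\label{lower}
H^j(G;V)\to H^j(X/G;V)\text{ is non-zero for some }V\ \Longrightarrow\ \text{the genus is at least }j+1.
\end{equation}
These are the closest earlier results on $g(\G)$ known to us.
\begin{itemize}
\item $g(A_{n-1})\geq n+1-\alpha(n)$, with equality for prime powers $n$ (\cite{Vassiliev}).
\item $g(A_5)=5$ (\cite{DPS}).
\item $g(A_{n-1})<n$ if $n$ is not of the form $\ell^a$ or $2\ell^a$ (\cite{Arone}).
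\item $g(\G)=d(\G)+1$ for the connected graphs of finite type other than type $A$ (\cite{DS}).
\item $g(\G)=d(\G)+1$ for a class of graphs containing the affine ones (\cite{MSV}).
\end{itemize}

\section{Schwarz genus and cohomology of Artin groups}\label{mainresult}
Throughout this section we write $k=k(\G)$ and $d=d(\G)$. We prove the two parts of the main result as separate theorems.

\begin{thm}\label{cohom}
Let $\G$ be any Coxeter graph. The homomorphism
\[
H^j(W;V)\to H^j(N(\G);V)
\]
is zero for all $W$-modules $V$ when $j>k$, and is non-zero for some $V$ when $j=k$.
\end{thm}

\begin{thm}\label{main}
For any Coxeter graph, $k+1\leq g(\G)\leq k+2$. If $d<2k$, then $g(\G)=k+1$.
\end{thm}

The proof has four steps. Subsection \ref{number} expresses $k$ through cochains on the Davis complex and compares it with $d$. Subsection \ref{transfer} shows that, in a range of dimensions, the genus can be bounded one prime at a time. In Subsection \ref{Sylow} we construct, for a subgroup $H\subset W$ of index prime to $\ell$, a free $H$-complex $X_H$ that receives a map from $\Sal$ and whose quotient has no $\ell$-torsion in cohomology above degree $k$. This gives the upper bounds. Subsection \ref{classes} produces a class of degree $k$ that survives, which gives the lower bounds.

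\subsection{The number $k(\G)$}\label{number}
We begin with a form of dimension shifting.

\begin{lem}\label{shift}
Let $h^*$ be a cohomological $\delta$-functor from an abelian category to abelian groups, with $h^j=0$ for all large $j$, and let $m\in\Z$. Suppose that every object is a quotient of an object $F$ such that $\ell$ is invertible on $h^j(F)$ for all $j>m$. Then $\ell$ is invertible on $h^j(V)$ for all objects $V$ and all $j>m$.
\end{lem}
\begin{proof}
We use descending induction on $j>m$. Choose an exact sequence $0\to V'\to F\to V\to0$ with $F$ as in the statement, and let $\ell$ act on the exact sequence
\[
h^j(V')\to h^j(F)\to h^j(V)\to h^{j+1}(V')\to h^{j+1}(F).
\]
It is bijective on the second, fourth and fifth terms. By the four lemma it is surjective on $h^j(V)$. Since $V$ was arbitrary, it is also surjective on $h^j(V')$. The other four lemma now shows that it is injective on $h^j(V)$.
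\end{proof}

In particular, the set in Definition \ref{vcd} is non-empty, so that $\vcd_\ell G\geq0$. Otherwise the lemma, applied to the cohomology of a torsion-free subgroup $G'$ of finite index with $F$ free, would make $\ell$ invertible on $H^0(G';\Z)$.

For a finite subgroup $Q\subset W$, let $B^*(Q)$ consist of the finitely supported integral cochains on $\Dav$ that are supported on cells $\sigma$ with $Q\subset W_\sigma$. If $Q$ stabilizes a face of $\sigma$, then it stabilizes $\sigma$. Hence $B^*(Q)$ is a subcomplex of $C^*_c(\Dav;\Z)$. Note that $B^*(Q)=B^*(\overline Q)$.

\begin{lem}\label{fixed}
The group $G=C_W(Q)$ acts properly and cocompactly on the contractible complex $\Dav^{\overline Q}$, and
\[
H^j(B^*(Q))\cong H^{j-\rk Q}(G;\Z G).
\]
Consequently, $k$ is the largest $j$ for which there are a prime $\ell$ and a finite $\ell$-subgroup $Q$ such that $\ell$ is not invertible on $H^j(B^*(Q))$.
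\end{lem}
\begin{proof}
Put $P=\overline Q$. The fixed set $\Dav^P$ meets the interior of a cell $\sigma$ exactly when $P\subset W_\sigma$. In that case $\sigma^P$ is a convex polytope of dimension $\dim\sigma-\rk Q$, and these polytopes are the cells of $\Dav^P$. The normal space of $\sigma^P$ in $\sigma$ is the span of the roots of $P$, compatibly with passage to faces. An orientation of this span therefore identifies $B^*(Q)$ with $C_c^{*-\rk Q}(\Dav^P;\Z)$.

There are finitely many $W$-orbits of pairs consisting of a cell and a subgroup of its stabilizer. So the normalizer $N_W(P)$ acts cocompactly on $\Dav^P$. Finally $C_W(P)\subset G\subset N_W(P)$, and these inclusions have finite index because $P$ is finite.
\end{proof}

\begin{prop}\label{range}
We have $k\leq d\leq 2k$. If $d=2k$, then every spherical subset of size $d$ has type
\[
I_2(m_1)\times\cdots\times I_2(m_k),
\]
where all $m_i$ are odd and no prime divides more than half of them. In particular, $d<2k$ if $\G$ is connected of finite type, or if some prime divides all odd labels $m(s,t)$ with $s\neq t$.
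\end{prop}
\begin{proof}
The inequality $k\leq d$ follows from Lemma \ref{fixed}, since $\dim\Dav=d$. For the rest we use only that $k\geq\rk Q$ for every subgroup $Q$ of prime power order.

We claim that a finite irreducible Coxeter group of rank $r$ has a $2$-subgroup $Q$ with $\rk Q>r/2$, unless it has type $I_2(m)$ with $m$ odd, in which case a reflection gives $\rk Q=r/2$. In type $A_{n-1}$, a Sylow $\ell$-subgroup has $\alpha_\ell(n)$ orbits on $\{1,\dots,n\}$, so
\begin{equation}\label{digits}
\rk Q=n-\alpha_\ell(n)\qquad\text{for a Sylow $\ell$-subgroup $Q$ of $\Sym_n$}.
\end{equation}
For $\ell=2$ this exceeds $(n-1)/2$ when $n=2$, and also when $n>3$ because $\alpha_2(n)\leq\log_2(n+1)$. The remaining case is $A_2=I_2(3)$. In the other types, let $Q$ be generated by the longest element. Then $\rk Q=r$, except that $\rk Q=r-1$ in type $D_r$ with $r$ odd, $\rk Q=4$ in type $E_6$, and $\rk Q=1$ in the odd dihedral types. This proves the claim.

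Let $T$ be spherical of size $d$. The product of these subgroups over the components of $\G_T$ shows that $k\geq d/2$, and that equality forces all components to be odd dihedral. If a prime $\ell$ divides $b$ of the labels $m_i$, then rotations generate an $\ell$-subgroup with $\rk Q=2b$. Hence $2b\leq k$.
\end{proof}

\subsection{The stable Euler class and the transfer}\label{transfer}
Let $G$ be a discrete group and $m\geq1$. Let $SE_mG$ be the unreduced suspension of $E_mG$. Its two poles are fixed by $G$, and we take the south pole as base point. Put
\[
Z=\Omega^\infty\Sigma^\infty SE_mG .
\]
For a subgroup $H\subset G$ and a free $H$-complex $X$, the set $[X,Z]^H$ of equivariant homotopy classes of unbased maps is an abelian group. The {\it stable Euler class}
\[
e_H(X)\in[X,Z]^H
\]
is the class of the constant map to the north pole. It is natural for $H$-maps and for restriction to subgroups. This is the usual stable obstruction to a section; see \cite{CJ,KW}.

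\begin{prop}\label{local}
Let $X$ be a connected free $G$-complex of dimension at most $2m-1$, with $X/G$ finite. Suppose that for every prime $\ell$ there is a subgroup $H\subset G$ of finite index prime to $\ell$ such that $e_H(X)$ has finite order prime to $\ell$. Then there is a $G$-map $X\to E_mG$.
\end{prop}
\begin{proof}
We first show that $e=e_G(X)$ vanishes. Put $Y=X/G$. Then $[X,Z]^G$ is the group of fibrewise stable maps over $Y$ from $Y\times S^0$ to $X\times_GSE_mG$. It is a module over the stable cohomotopy ring $\pi_s^0(Y)$ of fibrewise stable self-maps of $Y\times S^0$.

Fix $\ell$ and $H$. Let $n=[G:H]$, and let $b$ be the order of $e_H(X)$. Restriction to $H$ is composition with the projection $X\times_G(G/H)_+\to Y\times S^0$. The transfer of the finite covering $X/H\to Y$ is a fibrewise stable map in the opposite direction (\cite{KP,CJ}). The transfer followed by the projection is an element $t\in\pi_s^0(Y)$ of degree $n$ on each fibre. Since $be$ restricts to zero, we get $tbe=0$.

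The element $n-t$ vanishes at a point of the connected finite complex $Y$, so it is nilpotent. Expanding $(n-t)^a=0$ shows that $n^a$ is a multiple of $t$. Hence $n^abe=0$. Thus $e$ is annihilated by an integer prime to $\ell$, for every $\ell$, and so $e=0$.

An equivariant null-homotopy of $e$ is a $G$-map from $X$ to the space $\Pi$ of paths in $Z$ from the south pole to the north pole. The meridians of the suspension define a $G$-map $E_mG\to\Pi$. Non-equivariantly, this is the stabilization map $E_mG\to\Omega^\infty\Sigma^\infty E_mG$, which is $(2m-1)$-connected by Freudenthal's theorem. Since $X$ is free of dimension at most $2m-1$, the map $X\to\Pi$ lifts up to equivariant homotopy to $E_mG$, one orbit of cells at a time.
\end{proof}

The hypothesis can be checked in ordinary cohomology.

\begin{lem}\label{order}
Let $X$ be a free $H$-complex with $X/H$ finite. Suppose that for every $H$-module $V$ and every $j>m$, the group $H^j(X/H;V)$ has no $\ell$-torsion and the map $H^j(H;V)\to H^j(X/H;V)$ is zero. Then $e_H(X)$ has finite order prime to $\ell$.
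\end{lem}
\begin{proof}
The skeleta of $X$ give a finite filtration of $[X,Z]^H$ whose $j$th quotient is a subquotient of $H^j(X/H;\pi_jZ)$. The space $SE_mG$ is a wedge of $(m+1)$-spheres up to homotopy, so $\pi_jZ=0$ for $j\leq m$. The quotient for $j=m+1$ is thus a subgroup of $H^{m+1}(X/H;\pi_{m+1}Z)$. The image of $e_H(X)$ there is pulled back from $BH$ by naturality, so it is zero.

For $j>m+1$, the group $\pi_jZ$ is a direct sum of copies of a finite stable stem. So $H^j(X/H;\pi_jZ)$ has finite exponent, and by hypothesis the exponent is prime to $\ell$.
\end{proof}

\subsection{Sylow subgroups and the Salvetti complex}\label{Sylow}
By Selberg's lemma, $W$ has a torsion-free normal subgroup $W'$ of finite index. Fix a prime $\ell$, and let $H\subset W$ be the preimage of a Sylow $\ell$-subgroup of $W/W'$. Then $[W:H]$ is prime to $\ell$ and $[H:W']$ is a power of $\ell$. Every finite subgroup of $H$ embeds in $H/W'$, so it is an $\ell$-group.

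\subsubsection{Construction of $X_H$}
For a cell $\sigma$ of $\Dav$, put
\[
H_\sigma=H\cap W_\sigma,\qquad P_\sigma=\overline{H_\sigma}\subset W_\sigma .
\]
If $\tau$ is a face of $\sigma$, then $P_\tau\subset P_\sigma$. We may therefore repeat Definition \ref{Sal} with $P_\sigma$ in place of $W_\sigma$. The result is a complex $X_H$ with cells $(\sigma,c)$ for $c\in\Ch(P_\sigma)$, in which the faces of $(\sigma,c)$ are the cells $(\tau,c|_{P_\tau})$. Since $P_{h\sigma}=hP_\sigma h^{-1}$ for $h\in H$, the group $H$ acts on $X_H$.

\begin{lem}\label{free}
The complex $X_H$ is a free $H$-complex with finite quotient, and there is an $H$-map $\Sal\to X_H$.
\end{lem}
\begin{proof}
An element of $H$ that preserves $(\sigma,c)$ lies in $H_\sigma\subset P_\sigma$ and fixes $c\in\Ch(P_\sigma)$, so it is trivial. The quotient is finite because $H$ has finite index in $W$. The map sends $(\sigma,c)$ to $(\sigma,c|_{P_\sigma})$ by the identity of the polytope $\sigma$.
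\end{proof}

\subsubsection{Cohomology of $X_H$}

\begin{prop}\label{XH}
Let $V$ be an $H$-module and $j>k$. Then $\ell$ is invertible on $H^j(X_H/H;V)$, and the map $H^j(H;V)\to H^j(X_H/H;V)$ is zero.
\end{prop}
\begin{proof}
Consider covariant functors $\Phi$ from the poset of finite subgroups of $H$ to abelian groups. Such a functor defines a cochain complex
\[
C^j(\Phi)=\bigoplus_{\dim\sigma=j}\Phi(H_\sigma),
\]
where $\sigma$ runs over the cells of $\Dav$. The component of the coboundary from $\tau$ to $\sigma$ is $[\sigma:\tau]$ times the map $\Phi(H_\tau)\to\Phi(H_\sigma)$. This is well defined because $\Dav$ is locally finite. The construction is exact in $\Phi$ and commutes with direct sums.

For a finite subgroup $Q\subset H$, let $\Phi_Q$ be the representable functor, with value $\Z$ on the subgroups containing $Q$ and $0$ on the others. Then $C^*(\Phi_Q)=B^*(Q)$. As $Q$ is an $\ell$-group, Lemma \ref{fixed} shows that $\ell$ is invertible on the cohomology of this complex above degree $k$. Every functor is a quotient of a direct sum of functors $\Phi_Q$. By Lemma \ref{shift}, $\ell$ is invertible on $H^j(C^*(\Phi))$ for every $\Phi$ and every $j>k$.

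Now let $\Phi(Q)$ be the group of functions $\Ch(\overline Q)\to\Z$, with pullback of functions as structure maps. Then $C^*(\Phi)=C_c^*(X_H;\Z)$. So for $j>k$, the prime $\ell$ is invertible on
\[
H^j_c(X_H;\Z)\cong H^j(X_H/H;\Z H).
\]
Since $X_H/H$ is finite, the same holds with any free module as coefficients. A second application of Lemma \ref{shift} gives the first assertion.

Taking $Q=1$ in (\ref{k}), we see that every prime is invertible on $H^j(W;\Z W)$ for $j>k$. By Theorem \ref{Dav}, these groups vanish. The group $W'$ has a finite classifying space and $H^*(W';\Z W')\cong H^*(W;\Z W)$, so its cohomological dimension is at most $k$. Restriction and corestriction now show that $H^j(H;V)$ is annihilated by $[H:W']$ for $j>k$. This is a power of $\ell$, so the second assertion follows from the first.
\end{proof}

\subsection{A class of degree $k(\G)$}\label{classes}
By Lemma \ref{fixed}, we can choose a prime $\ell$ and a finite $\ell$-subgroup $Q$ such that $\ell$ is not invertible on $H^k(B^*)$, where $B^*=B^*(Q)$. After a conjugation, $P=\overline Q$ is a standard parabolic subgroup $W_J$. We have
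\begin{equation}\label{index}
\ell\ \text{ divides }\ [W_J:W_I]\qquad\text{for all } I\subsetneq J.
\end{equation}
Otherwise $W_I$ would contain a Sylow $\ell$-subgroup of $P$, and $Q$ would lie in a parabolic subgroup smaller than $P$.

\subsubsection{Construction of the coefficients}
Consider the right $P$-module
\[
R=\Z P\Big/\sum_{I\subsetneq J}\partial_I^J\,\Z P .
\]
Only the maximal $I$ matter here, since $\partial^J_I=\partial^J_{I'}\partial^{I'}_I$ for $I\subset I'\subset J$. Theorem \ref{Salvetti} therefore gives
\[
R\cong H^{\#J}(N(\G_J);\Z P)\cong H^{\#J}(M(\G_J);\Z),
\]
and $R$ is free abelian by Theorem \ref{Bri}. (If $J$ is empty, $R=\Z$.)

Let $L=\Hom(R,\Z)$, with the left action $(u\lambda)(x)=\lambda(xu)$, and let $\xi:L\to\Z$ be evaluation at the class of $1$. Then
\begin{equation}\label{kill}
\xi(\partial^J_I\lambda)=0\qquad(\lambda\in L,\ I\subsetneq J).
\end{equation}
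Because $R$ is free abelian, $L/\ell=\Hom(R,\F_\ell)$. The sign character sends $\partial_I^J$ to $[W_J:W_I]$, so by (\ref{index}) it defines an element $\epsilon\in L/\ell$. This element satisfies
\begin{equation}\label{eps}
u\epsilon=\sgn(u)\epsilon\quad(u\in P),\qquad \xi(\epsilon)=1\in\F_\ell .
\end{equation}

For a $P$-module $V$, and for $Y=\Dav$ or $\Sal$, let $C_P^*(Y;V)$ be the complex of finitely supported $P$-equivariant cellular cochains on $Y$ with values in $V$. Since $W$ acts properly and cocompactly on $Y$,
\[
C_P^*(Y;V)\cong\Hom_W(C_*(Y),\Ind_P^WV).
\]
For $Y=\Sal$, this complex computes $H^*(N(\G);\Ind_P^WV)$.

\subsubsection{Construction of the class}
Define $\rho:C_P^*(\Sal;L)\to B^*$ and $\iota:B^*/\ell\to C_P^*(\Dav;L/\ell)$ by
\[
(\rho f)(\sigma)=\xi\bigl(f(\theta\sigma)\bigr),\qquad (\iota a)(\sigma)=a(\sigma)\epsilon
\]
on the cells with $P\subset W_\sigma$, and by zero on the other cells.

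\begin{lem}\label{retract}
The maps $\rho$ and $\iota$ are cochain maps, and $(\rho\bmod\ell)\circ\pi^*\circ\iota$ is the identity of $B^*/\ell$.
\end{lem}
\begin{proof}
Let $\sigma$ be a cell with $P\subset W_\sigma$. An element $u\in P$ acts on its orientation by $\sgn(u)$. Hence $\iota a$ is equivariant by (\ref{eps}), and $\iota$ is a cochain map because $B^*$ is a subcomplex of $C_c^*(\Dav;\Z)$. The last assertion follows from $\pi\theta=\mathrm{id}$ and $\xi(\epsilon)=1$.

It remains to treat $\rho$. The value of $\rho\delta f-\delta\rho f$ on $\sigma$ is the sum of the terms $[\sigma:\tau]\,\xi(f(\theta\tau))$ over the facets $\tau$ of $\sigma$ that are not stabilized by $P$. We show that each $P$-orbit of such facets contributes zero.

Choose $\tau$ in the orbit with $P\cap W_\tau=W_I$, where $I\subsetneq J$, and orient it as part of $\partial\sigma$. The orbit contributes $\sum_{u\in W_J^I}\sgn(u)\,u\tau$ to $\partial\sigma$. Let $u\in W_J^I$. If the wall of a reflection $r$ separates $c_0$ from $u^{-1}c_0$, then $r\in P$ and $|ur|<|u|$. As $u$ is shortest in $uW_I$, we have $r\notin W_I$, and hence $r\notin W_\tau$. So $c_0$ and $u^{-1}c_0$ lie in the same element of $\Ch(W_\tau)$, which means that $\theta(u\tau)=u\,\theta(\tau)$. The contribution of the orbit is therefore $\xi(\partial_I^Jf(\theta\tau))$, and this is zero by (\ref{kill}).
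\end{proof}

\begin{prop}\label{survive}
The map $H^k(W;V)\to H^k(N(\G);V)$ is non-zero for $V=\Ind_P^W(L/\ell)$ or for $V=\Ind_P^WL$.
\end{prop}
\begin{proof}
Since $\Dav$ is contractible, $C_*(\Dav)$ is a resolution of $\Z$ by $W$-modules. It receives an augmentation-preserving chain map from a free resolution. As $C_*(\Sal)$ is free, $\pi_*:C_*(\Sal)\to C_*(\Dav)$ factors through this free resolution up to chain homotopy. Hence for each $a\in H^j(B^*/\ell)$, the class
\[
x_a=\pi^*\iota a\in H^j\bigl(N(\G);\Ind_P^W(L/\ell)\bigr)
\]
comes from $W$. By Lemma \ref{retract}, $\rho x_a=a$.

If $\ell$ is not surjective on $H^k(B^*)$, then there is a non-zero $a\in H^k(B^*/\ell)$, and $x_a$ is the required class. Otherwise $\ell$ is not injective on $H^k(B^*)$, so some $a\in H^{k-1}(B^*/\ell)$ has non-zero integral Bockstein $\beta a$. By naturality of the Bockstein for $0\to L\to L\to L/\ell\to0$, the class $\beta x_a\in H^k(N(\G);\Ind_P^WL)$ comes from $W$ and satisfies $\rho\beta x_a=\beta a\neq0$.
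\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{cohom}]
The assertion for $j=k$ is Proposition \ref{survive}. Let $j>k$, and let $x\in H^j(\Sal/W;V)$ come from $W$. Fix a prime $\ell$ and take $H$ as in Subsection \ref{Sylow}. By Lemma \ref{free}, the classifying map $\Sal/H\to BH$ factors through $X_H/H$ up to homotopy. By Proposition \ref{XH}, the pullback of $x$ to $\Sal/H$ is zero. The transfer gives $[W:H]\,x=0$. Thus $x$ is annihilated by an integer prime to $\ell$, for every $\ell$, and $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bound $g(\G)\geq k+1$ follows from Proposition \ref{survive} and (\ref{lower}). Put $m=k$ if $d<2k$, and $m=k+1$ otherwise. By Proposition \ref{range}, $\dim\Sal\leq 2m-1$ in both cases.

We apply Subsection \ref{transfer} with $G=W$. Fix a prime $\ell$ and take $H$ as in Subsection \ref{Sylow}. Since $m\geq k$, Proposition \ref{XH} and Lemma \ref{order} show that $e_H(X_H)$ has finite order prime to $\ell$. The class $e_H(\Sal)$ is its pullback under the map of Lemma \ref{free}, so it has the same property. Proposition \ref{local} now gives a $W$-map $\Sal\to E_mW$. By Theorems \ref{Salvetti} and \ref{Sch}, $g(\G)\leq m+1$.
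\end{proof}

\begin{cor}\label{group}
For any Coxeter graph $\G$, the largest $j$ such that
\[
p^*:H^j(W(\G);V)\to H^j(A(\G);V)
\]
is non-zero for some $W(\G)$-module $V$ is $k(\G)$.
\end{cor}
\begin{proof}
Combine Theorems \ref{cohom} and \ref{asph}.
\end{proof}

\begin{cor}\label{braid}
For every $n\geq2$,
\[
g(A_{n-1})=n+1-\alpha(n).
\]
In particular, $g(A_{n-1})=n$ if and only if $n$ is a prime power.
\end{cor}
\begin{proof}
When $W$ is finite, all centralizers are finite, so $k$ is the largest value of $\rk Q$ on a Sylow subgroup. By (\ref{digits}), $k(A_{n-1})=n-\alpha(n)$. Proposition \ref{range} gives $d<2k$, so Theorem \ref{main} applies.
\end{proof}

\begin{ex}
The first degrees that are not prime powers give the following values.
\[
\begin{array}{c|cccccccc}
n&6&10&12&14&15&18&20&21\\ \hline
g(A_{n-1})&5&9&11&13&13&17&19&19
\end{array}
\]
The degrees $10$, $14$ and $18$ are twice a prime power, so they are not covered by \cite{Arone}. The degree $15$ is the first in which the genus is less than $n-1$.
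\end{ex}

\begin{ex}
If $\G$ is of affine type, then $W$ is virtually $\Z^d$. The trivial subgroup gives $k=d$, and we recover the value $g(\G)=d+1$ of \cite{MSV}. In general both terms of (\ref{k}) contribute. For the disjoint union of $A_5$ and $\widetilde A_2$, the maximum is attained at a Sylow subgroup of $\Sym_6$. There $k=4+2$ and $g(\G)=7$, while $d+1=8$.
\end{ex}

\subsection{Configuration spaces and roots of polynomials}
We close with two applications. Let $\Conf_n(\R^r)$ be the space of ordered $n$-tuples of distinct points of $\R^r$. Blagojevi\'c, L\"uck and Ziegler \cite{BLZ} studied when the genus of its covering of the unordered space is maximal. Proposition \ref{local} gives the exact value.

\begin{thm}
For all $n,r\geq2$, the covering $\Conf_n(\R^r)\to\Conf_n(\R^r)/\Sym_n$ has Schwarz genus
\[
(r-1)(n-\alpha(n))+1.
\]
\end{thm}
\begin{proof}
We use two results of \cite{BZ}. First, $\Conf_n(\R^r)$ equivariantly deformation retracts onto a finite free $\Sym_n$-complex of dimension $(r-1)(n-1)$. Second, if $n$ is a power of $\ell$, then the Euler class of $r-1$ copies of the $(n-1)$-dimensional standard representation, with twisted $\F_\ell$ coefficients, is non-zero on $\Conf_n(\R^r)/\Sym_n$.

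Put $m=(r-1)(n-\alpha(n))$. For a prime $\ell$, write $n$ as a sum of $\alpha_\ell(n)$ powers $n_i$ of $\ell$, and put
\[
H=\prod_i\Sym_{n_i},\qquad Y=\prod_i\Conf_{n_i}(\R^r).
\]
The index of $H$ in $\Sym_n$ is prime to $\ell$. The space $Y$ is equivalent to a free $H$-complex of dimension $(r-1)(n-\alpha_\ell(n))\leq m$. As the space $Z$ of Subsection \ref{transfer} is $m$-connected, $e_H(Y)=0$. The inclusion $\Conf_n(\R^r)\subset Y$ gives $e_H(\Conf_n(\R^r))=0$. By Proposition \ref{range} in type $A_{n-1}$, we have $(r-1)(n-1)<2m$. Proposition \ref{local} shows that the genus is at most $m+1$.

For the lower bound, which is Vassiliev's argument, choose $\ell$ with $\alpha_\ell(n)=\alpha(n)$. Placing the blocks in disjoint balls gives an $H$-map $Y\to\Conf_n(\R^r)$. The product of the Euler classes of the factors is a non-zero class of degree $m$ on $Y/H$ that comes from $BH$. So $Y$ has no $H$-map to a free complex of dimension less than $m$, and the genus is at least $m+1$.
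\end{proof}

In Smale's model \cite{Smale}, an algorithm is a finite tree whose inputs are the real and imaginary parts of the coefficients of a polynomial. Each node either performs an arithmetic operation or branches according to an inequality.

\begin{cor}
Let $K$ be a compact set of monic polynomials of degree $n\geq2$ with simple roots, and let $\varepsilon>0$. There is an algorithm with at most $n-\alpha(n)$ branching nodes that finds all roots of every polynomial in $K$ to within $\varepsilon$. This number is optimal when $K$ is large enough and $\varepsilon$ is small enough.
\end{cor}
\begin{proof}
Put $m=n-\alpha(n)$. By Corollary \ref{braid}, there are open sets $U_0,\dots,U_m$ covering $K$, each with a continuous ordering of the roots. Write $K$ as a union of compact sets $K_i\subset U_i$. By the Weierstrass theorem, there are real polynomials $\phi_i$ in the inputs that are positive on $K_i$ and negative on $K\setminus U_i$. On the compact set $K\cap\{\phi_i\geq0\}\subset U_i$, approximate the ordered roots to within $\varepsilon$ by a polynomial map $f_i$. The algorithm tests $\phi_0,\dots,\phi_{m-1}$ in turn. It returns $f_i$ at the first positive value, and $f_m$ if there is none.

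Optimality is Smale's argument. Let $2\varepsilon$ be less than the least distance between two roots of a polynomial in $K$. Then the output at a leaf determines a continuous ordering of the roots near the inputs that reach this leaf. If $K$ contains the image of $\Sal/W$ under a homotopy equivalence, there must be at least $g(A_{n-1})=m+1$ leaves.
\end{proof}

\begin{rem}
Smale's original problem also admits polynomials with multiple roots. The lower bound applies to it, but we make no claim that the upper bound does.
\end{rem}

\end{document}
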